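\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ori}{or}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{flowthm}{Theorem \ref{flows}}
\newtheorem*{fiberthm}{Theorem \ref{fibered}}
\newtheorem*{facetthm}{Theorem \ref{facet}}
\newtheorem*{sclcor}{Corollary \ref{sclcorollary}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
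\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Pseudo-Anosov flows and facets of the scl norm ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every quasigeodesic pseudo-Anosov flow on a closed hyperbolic 3-manifold is dual to a codimension-one face of the Thurston norm ball, once the norm is extended to surfaces with boundary on closed geodesics, and that this face determines the flow. The interior of the face meets ordinary homology exactly when the flow is a suspension. On a rational homology sphere we obtain codimension-one faces of the unit ball of stable commutator length.
\end{abstract}

\section{Introduction}

This paper extends the correspondence between fibered faces and suspension flows to all quasigeodesic pseudo-Anosov flows, including those on manifolds with no second homology.

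Let $M$ be a closed oriented hyperbolic 3-manifold. By work of Thurston \cite{Thu86} and Fried \cite{Fri79}, a pseudo-Anosov flow on $M$ with a cross section determines a top-dimensional face of the Thurston norm ball, and the face determines the flow. Landry \cite{Lan19} showed how to read this face from the veering triangulation of the flow. Mosher \cite{Mos92} began the corresponding theory for flows without cross sections; see \cite{LMT24} for its present state. There the correspondence is much weaker. The face attached to a flow can have positive codimension, it is always empty if $b_1(M)=0$, and Parlak \cite{Par25} found inequivalent flows representing the same face.

These defects disappear if surfaces are allowed to have boundary. Let $L$ be the disjoint union of all primitive closed geodesics of $M$, and let $E(M)=H_2(M,L;\R)$ be the relative homology of the map $L\to M$. For a rational class $\alpha$, put
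\[
x(\alpha)=\inf\{\chi_-(S)/n\mid (S,\partial S)\to (M,L)\text{ represents }n\alpha\}.
\]
This is the relative Gromov norm, scaled so that it restricts to the Thurston norm on $H_2(M)\subset E(M)$. A \textbf{facet} of its unit ball is a codimension-one face with nonempty interior (Section \ref{sec:facets}). Since $E(M)$ has infinite dimension, there is no formal reason for any facet to exist.

A pseudo-Anosov flow $\phi$ gives an action of $\pi_1(M)$ on the circle at infinity of its orbit space. The relative Euler number of this action is a linear functional $e_\phi$ on $E(M)$, and the Milnor--Wood inequality says that $e_\phi\le x$. Let $\sigma_\phi$ be the face on which $e_\phi=x=1$. Call two flows \textbf{equivalent} if a homeomorphism homotopic to the identity takes the oriented orbits of one to those of the other.

\begin{flowthm}[Flows give facets]
Let $\phi$ be a quasigeodesic pseudo-Anosov flow on a closed oriented hyperbolic 3-manifold. Then $\sigma_\phi$ is a facet. Two such flows have the same facet if and only if they are equivalent.
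\end{flowthm}

Quasigeodesic flows include the pseudo-Anosov flows without perfect fits \cite{Fen16}, those almost transverse to finite depth foliations \cite{FM01}, and all Anosov flows which are not $\R$-covered \cite{Fen22}. Some hypothesis is needed, since $e_\phi=0$ for an $\R$-covered Anosov flow.

The classical theory is recovered by slicing with $H_2(M)$.

\begin{fiberthm}[Fibered faces]
For $\phi$ as above, the interior of $\sigma_\phi$ meets $H_2(M)$ if and only if $\phi$ has a cross section. In that case the intersection is the open fibered face of $\phi$.
\end{fiberthm}

At the other extreme, if $H_2(M)=0$ then $E(M)$ is the space of homogenized chains of conjugacy classes, $x$ is twice stable commutator length, and $e_\phi$ is the rotation quasimorphism $\rot_\phi$ of the circle action.

\begin{sclcor}
Let $\phi$ be a quasigeodesic pseudo-Anosov flow on a hyperbolic rational homology sphere. There is an integral chain $C_0$ such that for every integral chain $C$ and all large integers $n$,
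\[
\scl(nC_0+C)=\tfrac12\rot_\phi(nC_0+C)\in\Q .
\]
\end{sclcor}

The facets come from a theorem about hyperbolic groups.

\begin{facetthm}[Facets]
Let $\Gamma$ be a nonelementary torsion-free hyperbolic group with a minimal, strongly proximal, orientation-preserving action on $S^1$. If there is a continuous equivariant map $S^1\to\partial\Gamma$, then the Euler class of the action is dual to a facet.
\end{facetthm}

By \cite{Mit98} this also applies to torsion-free hyperbolic extensions of closed surface groups which preserve the orientation of the surface. It has a rigidity consequence (Corollary \ref{rigidity}): among all actions of $\Gamma$ on the circle, the given one is characterized up to semiconjugacy by having maximal Euler number on one compact surface, possibly disconnected and with boundary. For closed surface groups that is Matsumoto's theorem \cite{Mat87}.

The proof takes its cue from \cite{Lan19}, where a surface carried by a veering triangulation is recognized as a fiber by flipping it until it has visited every triangle. We replace the veering triangulation by the collection of all positively oriented ideal triangles in the circle. Any cycle made of such triangles is norm minimizing. We show that finitely many of them generate enough others under flips to express every class of $E(M)$, and that any finitely many of them lie in a cycle. The class of that cycle can then be perturbed in every direction without leaving the face.

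The closest earlier result is due to Calegari \cite{Cal09a}. He showed that the rotation quasimorphism of a hyperbolic surface with boundary is dual to a facet of the scl ball of its free fundamental group, proved the underlying immersion theorem for closed surfaces as well, and pointed out the analogy with the Thurston norm. His proof uses subgroup separability in surface groups. Marchand \cite{Mar23} developed the duality theory of the relative norm. A different generalization of the fibered cone, a cone of quasimorphisms attached to each flow without perfect fits, comes from work of Calegari, Loukidou and Zung; see \cite[Theorem 6.32]{CL26}. The nested arcs in Section \ref{sec:finite} are a version of Sullivan's coding of expanding actions \cite{Sul85}.

We do not prove a converse to Theorem \ref{flows}.

\begin{question*}
Does every facet in $E(M)$ which is dual to a circle action come from a pseudo-Anosov flow?
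\end{question*}

Appendix \ref{appendix} compares our combinatorial model of $E(M)$ with the usual definitions.

\section{Preliminaries}

Throughout, $\Gamma$ is a nonelementary torsion-free hyperbolic group and coefficients are real. Actions on $S^1=\R/\mathbb Z$ preserve orientation.

\subsection{The norm}

Let $\A$ be the set of maximal cyclic subgroups of $\Gamma$. Every nontrivial element lies in exactly one of them. The group acts on $\A$ by conjugation, written $A\mapsto gA$, and the stabilizer of $A$ is $A$ itself. Let $\Delta$ be the full simplex on $\A$. Then $\Gamma$ acts freely on the simplices of positive dimension, since an element preserving one has a power lying in two members of $\A$.

Let $C_*$ be the complex of oriented simplicial chains of $\Delta$ modulo $\Gamma$. Thus $C_2$ is spanned by triangles $(A,B,C)$, which are alternating in their entries and satisfy $(gA,gB,gC)=(A,B,C)$. Give it the $\ell^1$ norm and define
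\[
E=H_2(C_*),\qquad x(\alpha)=\tfrac12\inf\{\|z\|_1\mid z\text{ is a cycle representing }\alpha\}.
\]
Let $X$ be a $K(\Gamma,1)$, and let $L\to X$ consist of one primitive loop for each conjugacy class in $\A$. The following facts are standard, and are verified in Appendix \ref{appendix}.

\begin{proposition}\label{model}
\begin{enumerate}[label=(\alph*)]
\item There is a natural isomorphism $E\cong H_2(X,L)$.
\item For each $\beta\in E$ there are finitely many numbers $s_j,t_i$, elements $g_{j0},g_{j1},g_{j2}\in\Gamma$, and nontrivial elements $h_i\in H_i\in\A$ such that, for \emph{every} $A\in\A$, the chain
\[
z_A=\sum_j s_j\,(g_{j0}A,\,g_{j1}A,\,g_{j2}A)-\sum_i t_i\,(H_i,\,A,\,h_iA)
\]
is a cycle representing $\beta$. One may require each $h_i$ to lie in a prescribed finite-index subgroup of $H_i$. The coefficients can be taken rational if $\beta$ is rational.
\item For rational $\alpha$, the number $x(\alpha)$ is the infimum of $\chi_-(S)/n$ over maps $(S,\partial S)\to(X,L)$ representing $n\alpha$. The infimum is attained if $\alpha$ has a rational cycle of minimal norm.
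\item Bounded invariant cocycles on $\Delta$ compute $H^2_b(\Gamma)$, and a bounded class is determined by the functional it defines on $E$.
\item If $X$ is a closed oriented hyperbolic 3-manifold, then $x$ restricts to the Thurston norm on $H_2(X)$. If moreover $H_2(X)=0$, then $x(\alpha)=2\scl(\partial\alpha)$.
\end{enumerate}
\end{proposition}

\subsection{Facets}\label{sec:facets}

Let $e$ be a linear functional on $E$ with $e\le x$. Then $\C_e=\{\alpha\mid e(\alpha)=x(\alpha)\}$ is a convex cone. A class $\alpha$ with $x(\alpha)>0$ is \textbf{interior} to $\C_e$ if for every $\beta\in E$ we have $\alpha+t\beta\in \C_e$ when $|t|$ is small enough. If there is an interior class, we call $\C_e\cap\{x=1\}$ a \textbf{facet} and say that $e$ is \textbf{dual} to it. The facet then meets each finite-dimensional subspace through $\alpha$ in a top-dimensional face.

The sum of an interior class and any class of $\C_e$ is interior. Interior classes also determine the functional.

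\begin{lemma}\label{unique}
If $\alpha$ is interior to $\C_e$, and $e'\le x$ is a linear functional with $e'(\alpha)=x(\alpha)$, then $e'=e$.
\end{lemma}

\begin{proof}
For small $t$ of either sign, $e'(\alpha+t\beta)\le x(\alpha+t\beta)=e(\alpha+t\beta)$. Hence $te'(\beta)\le te(\beta)$.
\end{proof}

\subsection{The Euler class}

Let $\rho$ be an action of $\Gamma$ on $S^1$. Equivariantly choose an $A$-invariant probability measure $\mu_A$ on $S^1$ for each $A\in\A$. Let $\ori(u,v,w)\in\{0,\pm1\}$ be the cyclic orientation of a triple, and put
\[
c(A,B,C)=\int\ori(u,v,w)\,d\mu_A(u)\,d\mu_B(v)\,d\mu_C(w),\qquad e_\rho([z])=\tfrac12c(z).
\]
The invariant cocycle $c/2$ represents the real bounded Euler class of $\rho$, up to a conventional sign. So $e_\rho$ is independent of the measures and is unchanged by semiconjugacy. Since $|c|\le1$, we have $e_\rho\le x$. We write $\C_\rho$ for $\C_{e_\rho}$.

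An action is \textbf{minimal and strongly proximal} if every proper closed arc can be moved into every nonempty open arc. By Proposition \ref{model}(d), the following is contained in \cite[Theorem 1.3]{Bur11}.

\begin{theorem}[Burger]\label{burger}
Let $\rho$ be minimal and strongly proximal. Any action $\rho'$ with $e_{\rho'}=e_\rho$ is semiconjugate to $\rho$. If $\rho'$ is also minimal and strongly proximal, it is conjugate to $\rho$.
\end{theorem}

\subsection{Cannon--Thurston actions}

\begin{definition}
A \textbf{Cannon--Thurston action} is a minimal and strongly proximal action of $\Gamma$ on $S^1$ admitting a continuous equivariant map $\pi\colon S^1\to\partial\Gamma$.
\end{definition}

For $A\in\A$, let $P(A)\subset S^1$ be the set of points with finite $A$-orbit.

\begin{lemma}\label{periodic}
Suppose $\Gamma$ acts minimally on $S^1$ and $\pi\colon S^1\to\partial\Gamma$ is continuous and equivariant.
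\begin{enumerate}[label=(\alph*)]
\item For each $\eps>0$ there is $\eta>0$ such that every arc $I$ with $\diam\pi(I)<\eta$ has length less than $\eps$.
\item The sets $P(A)$ are finite, nonempty and pairwise disjoint. For a nontrivial element of $A$ fixing $P(A)$ pointwise, the points of $P(A)$ are alternately attracting and repelling.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\pi$ is onto because $\Gamma$ acts minimally on $\partial\Gamma$. It is not constant on any open arc, since finitely many translates of that arc cover $S^1$. Part (a) follows by compactness.

Let $h$ generate $A$, with attracting and repelling points $h^\pm\in\partial\Gamma$, and let $Z^\pm=\pi^{-1}(h^\pm)$. These are disjoint, nonempty, compact and $h$-invariant. Only finitely many components of $S^1\setminus Z^-$ meet $Z^+$, so some power $h^k$, $k>0$, preserves each of them. Let $W$ be one, and let $I\subset W$ be any compact arc containing $Z^+\cap W$. The sets $h^{kn}\pi(I)$ converge to $h^+$, so the length of $h^{kn}I$ tends to $0$ by (a). Hence $Z^+\cap W$ is a single point, and it is an attracting fixed point of $h^k$.

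Thus $Z^+$ is a finite set of attracting periodic points, and likewise $Z^-$ is a finite set of repelling ones. Every periodic point maps to $h^+$ or $h^-$, so $P(A)=Z^+\cup Z^-$. Distinct members of $\A$ have no common fixed point in $\partial\Gamma$, which gives disjointness.
\end{proof}

\section{Positive cycles and flips}

In this section and the next, $\rho$ is a fixed Cannon--Thurston action.

\subsection{Positive polygons}

A tuple $(A_1,\dots,A_k)$ in $\A$ is \textbf{positive} if $P(A_1),\dots,P(A_k)$ lie in pairwise disjoint closed arcs which occur in this counterclockwise order. For $k\ge3$ we call it a positive polygon.

A positive pair $G=(A,B)$ is a \textbf{gate}. Its \textbf{window} $W(A,B)$ is the unique component of $S^1\setminus(P(A)\cup P(B))$ running counterclockwise from a point of $P(A)$ to a point of $P(B)$. Its \textbf{hull} is the closed arc $S^1\setminus W(B,A)$, which contains $P(A)$, the window, and $P(B)$.

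A tuple $(A_1,\dots,A_j)$ is positive exactly when $(A_1,A_j)$ is a gate and $P(A_2),\dots,P(A_{j-1})$ lie, in order, in disjoint closed subarcs of its window. Consequently, if $(A_1,\dots,A_j)$ and $(A_j,\dots,A_k,A_1)$ are positive, then so is $(A_1,\dots,A_k)$. We call this \textbf{gluing} along the side $A_1A_j$.

A \textbf{positive chain} is a nonnegative combination of positive triangles in $C_2$. No cancellation occurs in such a combination, since $\Gamma$ preserves the orientation of the circle.

\begin{lemma}\label{calibrated}
If $z$ is a positive cycle, then $e_\rho([z])=x([z])=\frac12\|z\|_1$.
\end{lemma}

\begin{proof}
Each $\mu_A$ is supported on $P(A)$, so $c=1$ on positive triangles. Hence $\frac12\|z\|_1=e_\rho([z])\le x([z])\le\frac12\|z\|_1$.
\end{proof}

\subsection{Closing up}

A ping-pong argument completes any positive triangle to a four-holed sphere.

\begin{lemma}\label{closing}
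Every positive triangle occurs in a positive integral cycle.
\end{lemma}

\begin{proof}
Let the triangle be $(A_1,A_2,A_3)$, with indices taken mod 3. Put $U_i=W(A_i,A_{i+1})$. The circle is divided into consecutive arcs $K_1,U_1,K_2,U_2,K_3,U_3$, where $K_i$ is closed, contains $P(A_i)$, and has its endpoints in $P(A_i)$. Choose $u_i\in U_i$, and let $U_i^-$ and $U_i^+$ be the open parts of $U_i$ before and after $u_i$.

A nontrivial element of $A_i$ fixing $P(A_i)$ pointwise acts without fixed points on the arc $S^1\setminus K_i$. This arc begins with $U_i$ and ends with $U_{i-1}$. A suitable power $a_i$ of the element therefore has $a_i(u_{i-1})\in U_i^-$. Then $a_i$ preserves $K_i$ and sends the rest of $S^1\setminus U_{i-1}^+$ into $U_i^-$. It follows that
\[
d_i=a_ia_{i-1}a_{i-2}
\]
sends $S^1\setminus U_i^+$ into $U_i^-$. So $d_i\ne1$, and all its periodic points lie in $U_i$. If $D_i\in\A$ contains $d_i$, the triangle $(A_i,D_i,A_{i+1})$ is positive.

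Consider
\[
z=(A_1,A_2,A_3)+\sum_{i}(A_i,D_i,A_{i+1}),\qquad \partial z=\sum_i\big((D_i,A_{i+1})+(A_{i+1},D_{i+1})\big).
\]
Since $d_{i+1}=a_{i+1}d_ia_{i+1}^{-1}$, the element $a_{i+1}$ takes $(D_i,A_{i+1})$ to $(D_{i+1},A_{i+1})$. Thus $\partial z=0$ in $C_1$.
\end{proof}

\subsection{Flipping}

Fix a rational class $\alpha\in E$. A positive triangle is \textbf{visible} from $\alpha$ if it has positive coefficient in some rational positive cycle representing $\alpha$. A positive polygon is \textbf{visible} if all triangles spanned by its vertices are visible. These notions are $\Gamma$-invariant. By averaging cycles, any finite set of visible triangles occurs in a single rational positive cycle representing $\alpha$.

\begin{lemma}\label{exchange}
Let $\omega,\omega'$ be positive integral chains whose difference is a boundary in $C_2$. If the triangles of $\omega$ are visible, so are those of $\omega'$.
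\end{lemma}

\begin{proof}
Let $z$ be a rational positive cycle representing $\alpha$ which contains every triangle of $\omega$. For small rational $t>0$, the cycle $z-t\omega+t\omega'$ is positive, represents $\alpha$, and contains every triangle of $\omega'$.
\end{proof}

\begin{lemma}\label{gluing}
A polygon obtained by gluing two visible polygons is visible.
\end{lemma}

\begin{proof}
The polygon has one triangulation by visible triangles. Any three of its vertices span a triangle in some triangulation. Two triangulations differ by a sequence of flips, and a flip changes the associated chain by the boundary of a 3-simplex of $\Delta$. Apply Lemma \ref{exchange}.
\end{proof}

\section{Finitely many triangles suffice}\label{sec:finite}

\subsection{Contraction}

Fix a Cayley graph of $\Gamma$. There is an integer $K$ such that, whenever two geodesic rays have the same endpoint, every sufficiently late vertex of one is within $K$ of a vertex of the other \cite[III.H.3.3]{BH99}.

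\begin{lemma}\label{contraction}
There is $\lambda\in(0,\frac12]$, and for each $s>0$ a positive integer $D(s)$, with the following property. Let $u\in S^1$ and $f,g\in\Gamma$. Suppose $d(f,g)\ge D(s)$ and $g$ is within $K$ of a geodesic ray from $f$ to $\pi(u)$. If $I$ is an arc of length at most $\lambda$ containing $g^{-1}u$, then $f^{-1}gI$ has length less than $s$.
\end{lemma}

\begin{proof}
We may assume $f=1$. Gromov products are based at $1$, and $\delta$ is a hyperbolicity constant for them on $\Gamma\cup\partial\Gamma$. The constants $K_1,K_2$ below depend only on the Cayley graph.

Put $\xi_0=\pi(g^{-1}u)$. A ray from $g^{-1}$ to $\xi_0$ passes within $K$ of $1$, so $(g^{-1}|\xi_0)\le K_1$. By uniform continuity of $\pi$, choose $\lambda$ so that any two points in the image of an arc of length at most $\lambda$ have Gromov product greater than $K_1+\delta$. For $\xi\in\pi(I)$, the inequality
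\[
(g^{-1}|\xi_0)\ge\min\{(g^{-1}|\xi),(\xi|\xi_0)\}-\delta
\]
then gives $(g^{-1}|\xi)\le K_1+\delta$. So every ray from $1$ to a point of $g\pi(I)$ passes within a bounded distance of $g$. Any two points of $\pi(gI)$ therefore have Gromov product at least $|g|-K_2$. Thus $\diam\pi(gI)\to0$ uniformly as $|g|\to\infty$, and Lemma \ref{periodic}(a) finishes the proof.
\end{proof}

\subsection{The generating set}

Fix any $A_0\in\A$. Since $P(A_0)$ is finite and $\rho$ is minimal and strongly proximal, every nonempty open arc contains $P(gA_0)$ for some $g$. By compactness there is a finite set $\G$ of gates, with vertices conjugate to $A_0$ and hulls of length at most $\lambda$, whose windows cover $S^1$. We choose constants in the following order.
\begin{itemize}
\item Choose $\ell>0$ so that every open arc of radius $\ell$ lies in the window of a gate of $\G$. Put $D_0=D(\ell)$.
\item Put $\nu=\lambda/8$ and $D_1=D(\nu/2)$.
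\item Choose $\eps\in(0,\nu/2]$ so that each element of length at most $2D_1$ takes points at distance at least $\nu$ to points at distance at least $\eps$.
\item Put $R=\max\{2D_0+2K,\ D(\eps/2)\}$.
\end{itemize}
Let $\T$ be the set of all positive triangles whose vertices belong to gates $gG$ with $G\in\G$ and $|g|\le R$. This set is finite, and all its vertices are conjugate to $A_0$.

Through Proposition \ref{generation}, we assume that \emph{every triangle of $\T$ is visible from the rational class $\alpha$}.

\subsection{Approaching a point of the circle}

Let $u\in S^1$, and let $r(0),r(1),\dots$ be the vertices of a geodesic ray to $\pi(u)$. For each $n$, choose $G_n\in\G$ whose window contains the open $\ell$-neighborhood of $r(n)^{-1}u$. We call the sequence of gates $F_n=r(n)G_n$ an \textbf{approach} to $u$. The windows of the $F_n$ contain $u$, and their hulls shrink to $u$ by Lemma \ref{contraction}. For $g\in\Gamma$, the sequence $(gF_n)$ is an approach to $gu$.

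For gates $F=(A,B)$ and $F'=(A',B')$, write $F\succ F'$ if the hull of $F'$ lies in the window of $F$ and the resulting positive quadrilateral $(A,A',B',B)$ is visible. This relation is transitive, by Lemma \ref{gluing}.

\begin{lemma}\label{merging}
Let $(F_n)$ and $(F'_m)$ be approaches to the same point. For each $n$, we have $F_n\succ F'_m$ for all large $m$.
\end{lemma}

\begin{proof}
Let $r,r'$ be the two rays and $u$ the point. Suppose first that $g=r'(m)$ is within $K$ of the part of $r$ beyond $f=r(n)$, and that $D_0\le d(f,g)\le R$. By Lemma \ref{contraction}, the hull of $f^{-1}F'_m$ has length less than $\ell$. It contains $f^{-1}u$, so it lies in the window of $f^{-1}F_n$. The triangles spanned by these two gates belong to $\T$. Hence $F_n\succ F'_m$ in this case.

Apply this within a single approach, in steps of size between $D_0$ and $2D_0$. We get $F_n\succ F_{n'}$ whenever $n'\ge n+D_0$, and similarly for $(F'_m)$.

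Now take $n'\ge n+D_0$ so large that $r(n'+D_0+K)$ is within $K$ of some $r'(m')$. The first paragraph gives $F_{n'}\succ F'_{m'}$. Thus $F_n\succ F_{n'}\succ F'_{m'}\succ F'_m$ for all $m\ge m'+D_0$.
\end{proof}

\subsection{Ideal polygons}

An \textbf{ideal polygon} is a set of $k\ge3$ points of $S^1$. Call it \textbf{visible} if one can choose a gate from an approach to each point so that the $k$ hulls are disjoint and the resulting positive $2k$-gon is visible. By Lemmas \ref{merging} and \ref{gluing}, the same is then true of \emph{all sufficiently late gates of arbitrary approaches}.

Visibility of ideal polygons is $\Gamma$-invariant and passes to subsets. It is also preserved by gluing. Indeed, let $u_1,\dots,u_k$ be in counterclockwise order, with $\{u_1,\dots,u_j\}$ and $\{u_j,\dots,u_k,u_1\}$ visible. For late gates $(A_i,B_i)$ at $u_i$, the polygons
\[
(B_1,A_2,B_2,\dots,A_j,B_j)\quad\text{and}\quad(B_j,A_{j+1},B_{j+1},\dots,A_k,B_k,A_1,B_1)
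\]
are visible, and they glue along $B_1B_j$ to the full $2k$-gon.

Say an ideal polygon is \textbf{separated} if its points are pairwise at least $\eps$ apart. Separated polygons are visible. To see this, use approaches whose rays start at $1$, and take the gates of index $D(\eps/2)\le R$. Their hulls are disjoint, and the triangles they span belong to $\T$.

\begin{proposition}\label{allvisible}
Every ideal polygon is visible.
\end{proposition}

\begin{proof}
By gluing, it is enough to treat a triangle $\{u,v,w\}$. Write $N_s(p)$ for the closed arc of radius $s$ about $p$.

We first move the triangle by $\Gamma$. If $r$ is a ray from $1$ to $\pi(u)$, the arcs $r(n)N_{4\nu}(r(n)^{-1}u)$ shrink to $u$ by Lemma \ref{contraction}. One of them omits $v$, so $r(n)^{-1}u$ and $r(n)^{-1}v$ are more than $4\nu$ apart. The point $r(n)^{-1}w$ is at least $2\nu$ from one of these two. After translating and renaming, we may therefore assume that $w$ is at least $2\nu$ from both $u$ and $v$.

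With this normalization, let $r$ be a ray from $1$ to $\pi(u)$, and put
\[
f_j=r(jD_1),\qquad I_j=f_jN_\nu(f_j^{-1}u).
\]
Let $p_j,q_j$ be the endpoints of $I_j$. By Lemma \ref{contraction}, the arcs $I_j$ shrink to $u$ and
\begin{equation}\label{nested}
f_j^{-1}I_{j+1}\subset N_{\nu/2}(f_j^{-1}u).
\end{equation}
If $v\notin I_1$, then $u$ and $v$ are at least $\eps$ apart by the choice of $\eps$, so the triangle is separated. Otherwise let $j\ge1$ be the largest index with $v\in I_j$. We claim that the ideal polygons
\[
\{w,p_0,q_0\},\qquad f_i^{-1}\{p_i,p_{i+1},q_{i+1},q_i\}\quad(0\le i\le j-2),\qquad f_{j-1}^{-1}\{p_{j-1},u,v,q_{j-1}\}
\]
are separated. This is clear for the first. In the others, the two outer points are $2\nu$ apart, and they are at least $\nu/2$ from the two inner points by \eqref{nested}. It remains to separate the inner points. The points $f_{i+1}^{-1}p_{i+1}$ and $f_{i+1}^{-1}q_{i+1}$ are $2\nu$ apart, and $f_{j+1}^{-1}u$ and $f_{j+1}^{-1}v$ are more than $\nu$ apart. Since $f_i^{-1}f_{i+1}$ and $f_{j-1}^{-1}f_{j+1}$ have length at most $2D_1$, the claim follows from the choice of $\eps$.

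These polygons are therefore visible, and remain so when the factors $f_i^{-1}$ and $f_{j-1}^{-1}$ are removed. They then glue along the chords $p_iq_i$ to a visible polygon containing $u$, $v$ and $w$.
\end{proof}

\subsection{The facet}

\begin{proposition}\label{generation}
Suppose every triangle of $\T$ is visible from the rational class $\alpha$. Then for each $\beta\in E$ and all small $|t|$, the class $\alpha+t\beta$ is represented by a positive cycle, which is rational if $\beta$ and $t$ are. In particular $\alpha$ is interior to $\C_\rho$.
\end{proposition}

\begin{proof}
Represent $\beta$ by the cycles $z_A$ of Proposition \ref{model}(b), with each $h_i$ fixing $P(H_i)$ pointwise. We will choose $A$ so that every nonzero triangle of $z_A$ is, up to sign, a visible positive triangle.

By Lemma \ref{periodic}, only countably many points of $S^1$ have nontrivial stabilizer. Let $u$ be any other point, and let $A$ be the first vertex of a late gate in an approach to $u$. Only finitely many conditions will be placed on how late the gate is.

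Consider a term $(g_0A,g_1A,g_2A)$. It is zero unless $g_0,g_1,g_2$ are distinct. In that case $\{g_0u,g_1u,g_2u\}$ is an ideal triangle, and the term is visible up to sign by Proposition \ref{allvisible}.

Next consider a term $(H,A,hA)$. Let $J$ be the component of $S^1\setminus P(H)$ containing $u$, and let $y$ be its endpoint which is attracting for $h$. Let $J'$ be the component on the other side of $y$. Choose $u'\in J'$, and let $A'$ be the first vertex of a late gate in an approach to $u'$. The points
\[
u,\ hu,\ y,\ hu',\ u'
\]
occur in this cyclic order. Assume it is counterclockwise; in the other case all orientations below are reversed. By Proposition \ref{allvisible}, the quadrilateral $(A,hA,hA',A')$ is visible. Coning from the vertex $H$ shows that a triangulation of it differs by a boundary from
\[
(H,A,hA)+(H,hA,hA')+(H,hA',A')+(H,A',A).
\]
The second and fourth terms cancel in $C_2$, because $h$ fixes $H$. The first and third are positive triangles, since $P(A),P(hA)\subset J$ and $P(hA'),P(A')\subset J'$. By Lemma \ref{exchange}, $(H,A,hA)$ is visible.

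Finally, let $z$ be a rational positive cycle representing $\alpha$ which contains all the visible triangles just found. Then $z+tz_A$ is positive for small $|t|$. By Lemma \ref{calibrated}, $\alpha+t\beta\in\C_\rho$ and $x(\alpha)>0$.
\end{proof}

\begin{theorem}[Facets]\label{facet}
Let $\rho$ be a Cannon--Thurston action of a nonelementary torsion-free hyperbolic group. Then $e_\rho$ is dual to a facet. More precisely, $\C_\rho$ has a rational interior class $\alpha_0$, and for rational $\beta$ and small rational $t$ the norm of $\alpha_0+t\beta$ is attained by a surface.
\end{theorem}

\begin{proof}
By Lemma \ref{closing}, each of the finitely many triangles of $\T$ occurs in a positive integral cycle. Let $\alpha_0$ be the class of the sum of these cycles. Every triangle of $\T$ is visible from $\alpha_0$, so Proposition \ref{generation} applies. The last statement follows from Lemma \ref{calibrated} and Proposition \ref{model}(c).
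\end{proof}

\begin{corollary}[Rigidity]\label{rigidity}
Every action $\rho'$ of $\Gamma$ on $S^1$ satisfies $e_{\rho'}(\alpha_0)\le e_\rho(\alpha_0)$. Equality holds if and only if $\rho'$ is semiconjugate to $\rho$.
\end{corollary}

\begin{proof}
We have $e_{\rho'}(\alpha_0)\le x(\alpha_0)=e_\rho(\alpha_0)$. By Lemma \ref{unique}, equality holds exactly when $e_{\rho'}=e_\rho$. Apply Theorem \ref{burger}.
\end{proof}

\section{Flows and fibered faces}

From now on $\Gamma=\pi_1(M)$, where $M$ is a closed oriented hyperbolic 3-manifold.

\subsection{The circle of a flow}

Let $\phi$ be a pseudo-Anosov flow on $M$. The orbit space $\OO$ of its lift to the universal cover is a plane with two transverse singular foliations. Fenley \cite{Fen12} compactified $\OO$ by a circle $\partial\OO$, to which the action of $\Gamma$ extends. Orient $\OO$ so that its orientation, followed by the flow direction, is that of $M$. Let $\rho_\phi$ be the action on $\partial\OO$, and write $e_\phi$ and $\C_\phi$ for its functional and cone. Equivalent flows have the same functional, and reversing the flow changes its sign.

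\begin{proposition}\label{flowCT}
If $\phi$ is quasigeodesic, then $\rho_\phi$ is a Cannon--Thurston action.
\end{proposition}

\begin{proof}
A continuous equivariant map $\pi\colon\partial\OO\to\partial\Gamma$ exists by \cite[Corollary I]{Fen16}; see also \cite{Fra15}. Hence $\Gamma$ has no finite orbit in $\partial\OO$, so the plane $\OO$ is neither trivial nor skew. For such flows we quote two facts from \cite{BFM22,BBM24}. The action on $\partial\OO$ is minimal. There is a periodic point of $\OO$ which is not the corner of a lozenge, and if $A\in\A$ contains its stabilizer, then $P(A)$ is the set of ends of its stable and unstable leaves.

The action has attracting periodic points by Lemma \ref{periodic}, so it is not equicontinuous. By a theorem of Margulis and Ghys \cite[Theorem 3.5]{Bur11}, its centralizer is finite cyclic, and the action is strongly proximal if the centralizer is trivial.

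Suppose $\theta\neq1$ lies in the centralizer. The attracting points in $P(A)$ form the set $Z$ of ends of one leaf, and $\theta$ preserves $Z$. For $g\notin A$, it also preserves the disjoint set $gZ$. Since $\theta$ is conjugate to a nontrivial rotation, $Z$ and $gZ$ cannot lie in disjoint arcs. But they are the sets of ends of two disjoint leaves of the same foliation, a contradiction.
\end{proof}

\subsection{The facet of a flow}

\begin{theorem}[Flows give facets]\label{flows}
Let $\phi$ be a quasigeodesic pseudo-Anosov flow on $M$. Then $\sigma_\phi$ is a facet. If $\psi$ is another such flow and $\C_\psi$ contains an interior class of $\C_\phi$, then $\phi$ and $\psi$ are equivalent. In particular, $\sigma_\phi=\sigma_\psi$ if and only if $\phi$ and $\psi$ are equivalent.
\end{theorem}

\begin{proof}
The first statement follows from Proposition \ref{flowCT} and Theorem \ref{facet}.

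For the second, Lemma \ref{unique} gives $e_\psi=e_\phi$, so $\rho_\psi$ and $\rho_\phi$ are conjugate by Theorem \ref{burger}. By \cite{BFM22,BBM24}, conjugate actions on the circles at infinity come from conjugate actions on the orbit spaces, and hence from an orbit equivalence inducing the identity on $\Gamma$. Since $M$ is aspherical, this orbit equivalence is homotopic to the identity. It preserves the direction of orbits, for otherwise $e_\psi=-e_\phi$, whereas $e_\psi=e_\phi\ne0$.
\end{proof}

If $H_2(M)=0$, the bounded Euler class of $\rho_\phi$ is the coboundary of a unique homogeneous quasimorphism. This is the rotation quasimorphism $\rot_\phi$, with sign chosen so that $e_\phi(\alpha)=\rot_\phi(\partial\alpha)$.

\begin{corollary}\label{sclcorollary}
Let $\phi$ be a quasigeodesic pseudo-Anosov flow on a hyperbolic rational homology sphere. There is an integral chain $C_0$ such that for every integral chain $C$ and all large integers $n$,
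\[
\scl(nC_0+C)=\tfrac12\rot_\phi(nC_0+C)\in\Q .
\]
\end{corollary}

\begin{proof}
Take $C_0$ to be a positive multiple of $\partial\alpha_0$ which is integral, and apply Proposition \ref{model}(e). The values are rational because each $\mu_A$ may be taken uniform on the finite set $P(A)$.
\end{proof}

\subsection{Fibered faces}

\begin{lemma}\label{fiberinterior}
If $S$ is a connected cross section to a pseudo-Anosov flow $\phi$ on $M$, then $[S]$ is interior to $\C_\phi$.
\end{lemma}

\begin{proof}
A flow with a cross section is quasigeodesic. The orbit space is identified with the universal cover of $S$, and $\partial\OO$ with its circle at infinity. So the normal subgroup $N=\pi_1(S)$ acts as a cocompact Fuchsian group. A maximal cyclic subgroup of $N$ is maximal in $\Gamma$, since $\Gamma/N\cong\mathbb Z$. Choose $A_0\subset N$ in the construction of $\T$. By Proposition \ref{generation}, it is enough to show that each positive triangle $(A,B,C)$ with vertices in $N$ is visible from $[S]$.

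The axes of $A,B,C$ in the hyperbolic plane bound disjoint half-planes, and their common perpendiculars cut out a right-angled hexagon. High powers of generators of $A,B,C$ generate a Schottky group. Its convex core is a four-holed sphere $\Sigma$ which contains the hexagon and has the images of the axes as three of its boundary curves. By Scott's theorem \cite{Sco78}, $\Sigma$ embeds in a finite cover $S'$ of $S$.

Cut $S'$ along $\partial\Sigma$, and cut the pieces into right-angled hexagons, including the given one. A lift of each hexagon abuts three axes, which define a positive triangle. The sum of these triangles is a positive cycle containing $(A,B,C)$. It represents $[S']$, a positive multiple of $[S]$.
\end{proof}

Let $M'\to M$ be a regular cover of finite degree $d$, with fundamental group $\Gamma'$ and lifted flow $\phi'$. The correspondence $A\mapsto A\cap\Gamma'$ identifies the simplices $\Delta$ of the two groups, and one cocycle $c$ serves for both flows. There are a projection $p\colon E(M')\to E(M)$ and a transfer $\tau\colon E(M)\to E(M')$, which sends a triangle to the sum of its $d$ lifts.

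\begin{lemma}\label{transfer}
Let $\phi$ be quasigeodesic. If $\alpha$ is interior to $\C_\phi$, then $\tau\alpha$ is interior to $\C_{\phi'}$.
\end{lemma}

\begin{proof}
The map $p$ preserves Euler numbers and does not increase $x$. The map $\tau$ multiplies Euler numbers by $d$, and multiplies $x$ by at most $d$. Hence $p(\C_{\phi'})\subset\C_\phi$ and $\tau(\C_\phi)\subset\C_{\phi'}$. The deck group preserves $\C_{\phi'}$.

By Theorem \ref{flows}, $\C_{\phi'}$ has an interior class $\alpha'$. For small $t>0$ we have $\alpha-t\,p\alpha'\in\C_\phi$. Then
\[
\tau\alpha=\tau(\alpha-t\,p\alpha')+t\sum_{g\in\Gamma/\Gamma'}g\alpha'
\]
is the sum of the interior class $t\alpha'$ and a class of $\C_{\phi'}$.
\end{proof}

\begin{theorem}[Fibered faces]\label{fibered}
Let $\phi$ be a quasigeodesic pseudo-Anosov flow on $M$. The interior of $\sigma_\phi$ meets $H_2(M)$ if and only if $\phi$ has a cross section. In that case the intersection is the open fibered face of $\phi$.
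\end{theorem}

\begin{proof}
Let $V$ be the set of classes in $H_2(M)$ which are interior to $\C_\phi$. It is an open convex cone in $H_2(M)$.

Suppose $\phi$ has a cross section. By \cite{Fri79}, every rational class in its open fibered cone is a positive multiple of the class of a connected cross section. By Lemma \ref{fiberinterior} and convexity, $V$ contains that open cone. The Thurston norm is linear on $V$, so $V$ is no larger.

Conversely, suppose $V$ is nonempty, and choose a rational $\alpha\in V$. By Agol's theorems \cite[Theorem 5.1]{Ago08} and \cite{Ago13}, there is a finite regular cover $M'$ such that $\tau\alpha$ lies in the closure of a fibered cone. By Lemma \ref{transfer}, the Thurston norm of $M'$ is linear near $\tau\alpha$. So $\tau\alpha$ lies in the interior of that cone, and is a fibered class. The kernel of the homomorphism dual to $\alpha$ is then finitely generated, so $\alpha$ is fibered by Stallings' theorem. Let $\psi$ be the suspension flow of its pseudo-Anosov monodromy. Then $\alpha\in\C_\psi$ by Lemma \ref{fiberinterior}, and $\phi$ is equivalent to $\psi$ by Theorem \ref{flows}.
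\end{proof}

\begin{remark}
On $H_2(M)$, the functional $e_\phi$ is minus the Euler class of the normal bundle of $\phi$. The theorem of Gabai and Mosher on flows almost transverse to finite depth foliations, together with \cite{FM01}, therefore puts every rational class of $H_2(M)$ in $\C_\phi$ for some quasigeodesic pseudo-Anosov flow $\phi$; see \cite[Section 6]{Cal06}. Granting that theorem, Lemma \ref{unique} and Theorem \ref{fibered} show that a class of $H_2(M)$ is interior to the cone on \emph{some} facet if and only if it lies in an open fibered cone. Nothing else in this paper depends on the Gabai--Mosher theorem.
\end{remark}

\appendix

\section{Comparison with the Thurston norm and scl}\label{appendix}

Here we prove Proposition \ref{model}. Closely related statements appear in \cite{Cal09b,Mar23}.

\begin{proof}[Proof of (a)]
Let $Y$ be the universal cover of the mapping cylinder of $L\to X$. The preimage of $L$ is a disjoint union of lines, one for each $A\in\A$. Collapsing each line to a point gives a contractible complex $\widehat Y$ containing $\A$, and $\Gamma$ acts freely on its other cells. The simplex $\Delta$ has the same properties. By obstruction theory, the identity of $\A$ extends to an equivariant map $\widehat Y\to\Delta$, unique up to equivariant homotopy rel $\A$, and this map is an equivariant homotopy equivalence. Therefore $H_2(X,L)\cong H_2(\Delta/\Gamma,\A/\Gamma)=E$.
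\end{proof}

\begin{proof}[Proof of (b)]
Take $X$ to be the bar construction, whose simplices are tuples of elements of $\Gamma$ modulo translation. Replacing the loops of $L$ by nonzero powers $h_i\in H_i$ does not change real or rational homology. So $\beta$ is represented by a chain $\sum s_j(g_{j0},g_{j1},g_{j2})$ with boundary $\sum t_i(1,h_i)$, together with cylinders joining these loops to $L$. For any $A$, the map to $\Delta$ may be chosen to send each vertex $g$ to $gA$, and the cylinder over $h_i$ to the triangle with vertices $H_i,A,h_iA$. It then takes our relative cycle to $z_A$. The class of $z_A$ is independent of $A$ by the uniqueness in (a).
\end{proof}

\begin{proof}[Proof of (c)]
Given an integral cycle with $m$ triangles, glue cancelling edges in pairs and truncate the vertices. The result is a compact oriented surface with $\chi_-=m/2$. The holonomy of each boundary curve fixes a vertex of $\Delta$, so the surface maps to $(X,L)$, and it represents the class of the cycle. This shows that the infimum is at most $x$, and gives the statement about attainment once the reverse inequality is known.

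Conversely, let $S$ be a connected surface mapping to $(X,L)$. If $\chi(S)<0$ and $\partial S\ne\varnothing$, cut $S$ along arcs into $2\chi_-(S)$ hexagons. A lift of a hexagon to $Y$ abuts three lines, so we get a cycle of norm at most $2\chi_-(S)$ representing $[S]$. If $S$ is closed and $\chi(S)<0$, apply this to a cover of degree $d$ with a disk removed, the disk being mapped to a point of $L$, and let $d\to\infty$. If $\chi(S)\ge0$, use self-maps of degree $d$ in place of covers and remove three disks. In every case $x([S])\le\chi_-(S)$.
\end{proof}

\begin{proof}[Proof of (d)]
The stabilizers of points of $\A$ are amenable, so bounded invariant alternating cochains on $\A$ compute $H_b^*(\Gamma)$ isometrically \cite[Chapter 4]{Frig17}. Suppose a bounded class vanishes on $H_2(X)\subset E$. It is then the coboundary of a homogeneous quasimorphism $q$. Evaluate it on the cycles of (b), with $h_i$ replaced by $h_i^n$ and $t_i$ by $t_i/n$, and let $n\to\infty$. This shows that its value on $\beta$ is $\sum t_iq(h_i)=q(\partial\beta)$. If the class vanishes on all of $E$, then $q$ vanishes on every chain $g+h-gh$. So $q$ is a homomorphism and the class is zero.
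\end{proof}

\begin{proof}[Proof of (e)]
By the Hahn--Banach theorem and the isometry in (d), $2x(\alpha)$ is the largest value taken on $\alpha$ by a bounded class of norm at most $1$. For $\alpha\in H_2(X)$ this is the Gromov norm, which is twice the Thurston norm by \cite[Corollary 6.18]{Gab83}. If $H_2(X)=0$, then $\alpha$ is determined by $\partial\alpha$, and (c) becomes the description of $2\scl(\partial\alpha)$ by surfaces; see \cite[Section 2.6]{Cal09b} and \cite[Proposition A]{Mar23}.
\end{proof}

\begin{thebibliography}{BBM24}
\small

\bibitem[Ago08]{Ago08} I. Agol, Criteria for virtual fibering, \emph{J. Topol.} 1 (2008).

\bibitem[Ago13]{Ago13} I. Agol, The virtual Haken conjecture, with an appendix by I. Agol, D. Groves and J. Manning, \emph{Doc. Math.} 18 (2013).

\bibitem[BBM24]{BBM24} T. Barthelm\'e, C. Bonatti and K. Mann, Non-transitive pseudo-Anosov flows, arXiv:2411.03586.

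\bibitem[BFM22]{BFM22} T. Barthelm\'e, S. Frankel and K. Mann, Orbit equivalences of pseudo-Anosov flows, arXiv:2211.10505.

\bibitem[BH99]{BH99} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Bur11]{Bur11} M. Burger, An extension criterion for lattice actions on the circle, in \emph{Geometry, rigidity, and group actions}, Univ. of Chicago Press, 2011; arXiv:0905.0136.

\bibitem[Cal06]{Cal06} D. Calegari, Universal circles for quasigeodesic flows, \emph{Geom. Topol.} 10 (2006).

\bibitem[Cal09a]{Cal09a} D. Calegari, Faces of the scl norm ball, \emph{Geom. Topol.} 13 (2009).

\bibitem[Cal09b]{Cal09b} D. Calegari, \emph{scl}, MSJ Memoirs 20, 2009.

\bibitem[CL26]{CL26} D. Calegari and I. Loukidou, CaTherine wheels, arXiv:2604.24619.

\bibitem[Fen12]{Fen12} S. Fenley, Ideal boundaries of pseudo-Anosov flows and uniform convergence groups with connections and applications to large scale geometry, \emph{Geom. Topol.} 16 (2012).

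\bibitem[Fen16]{Fen16} S. Fenley, Quasigeodesic pseudo-Anosov flows in hyperbolic 3-manifolds and connections with large scale geometry, \emph{Adv. Math.} 303 (2016); arXiv:1405.4542.

\bibitem[Fen22]{Fen22} S. Fenley, Non $\R$-covered Anosov flows in hyperbolic 3-manifolds are quasigeodesic, arXiv preprint, 2022.

\bibitem[FM01]{FM01} S. Fenley and L. Mosher, Quasigeodesic flows in hyperbolic 3-manifolds, \emph{Topology} 40 (2001).

\bibitem[Fra15]{Fra15} S. Frankel, Quasigeodesic flows and sphere-filling curves, \emph{Geom. Topol.} 19 (2015).

\bibitem[Fri79]{Fri79} D. Fried, Fibrations over $S^1$ with pseudo-Anosov monodromy, \emph{Ast\'erisque} 66--67 (1979).

\bibitem[Frig17]{Frig17} R. Frigerio, \emph{Bounded cohomology of discrete groups}, Amer. Math. Soc., 2017.

\bibitem[Gab83]{Gab83} D. Gabai, Foliations and the topology of 3-manifolds, \emph{J. Differential Geom.} 18 (1983).

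\bibitem[Lan19]{Lan19} M. Landry, Stable loops and almost transverse surfaces, \emph{Groups Geom. Dyn.} 17 (2023); arXiv:1903.08709.

\bibitem[LMT24]{LMT24} M. Landry, Y. Minsky and S. Taylor, Transverse surfaces and pseudo-Anosov flows, arXiv:2406.17717.

\bibitem[Mar23]{Mar23} A. Marchand, Bavard duality for the relative Gromov seminorm, arXiv:2305.02149.

\bibitem[Mat87]{Mat87} S. Matsumoto, Some remarks on foliated $S^1$ bundles, \emph{Invent. Math.} 90 (1987).

\bibitem[Mit98]{Mit98} M. Mitra, Cannon--Thurston maps for hyperbolic group extensions, \emph{Topology} 37 (1998).

\bibitem[Mos92]{Mos92} L. Mosher, Dynamical systems and the homology norm of a 3-manifold II, \emph{Invent. Math.} 107 (1992).

\bibitem[Par25]{Par25} A. Parlak, Mutations and faces of the Thurston norm ball dynamically represented by multiple distinct flows, \emph{Geom. Topol.} 29 (2025).

\bibitem[Sco78]{Sco78} P. Scott, Subgroups of surface groups are almost geometric, \emph{J. London Math. Soc.} 17 (1978).

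\bibitem[Sul85]{Sul85} D. Sullivan, Quasiconformal homeomorphisms and dynamics II, \emph{Acta Math.} 155 (1985).

\bibitem[Thu86]{Thu86} W. Thurston, A norm for the homology of 3-manifolds, \emph{Mem. Amer. Math. Soc.} 59 (1986), no. 339.

\end{thebibliography}

\end{document}
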